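\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bL}{\underline{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jt}{\langle t\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Classification of Singularities in the $O(3)$ $\sigma$-Model]
{On the Classification of Singularities in the Critical $O(3)$ $\sigma$-Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite time singularities of smooth $k$-equivariant wave maps from $\R^{2+1}$ into $\mathbb{S}^2$ for all $k\geqslant3$, with no restriction on the size of the data. Every such singularity is a tower of harmonic maps with alternating orientations. Each map in the tower shrinks at an explicit log-modified self-similar rate, whose exponent and constant depend only on $k$ and on its position. Towers of every height arise from smooth data, and every singularity consisting of a single harmonic map is stable.
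\end{abstract}

\maketitle

\section{Introduction}

The classical $O(3)$ $\sigma$-model describes maps $\Phi:\R^{2+1}\to\mathbb{S}^2\subset\R^3$ which are critical for the action $\frac12\int\pa^\alpha\Phi\cdot\pa_\alpha\Phi$. These \emph{wave maps} solve
\begin{equation}\label{WM}
\pa_t^2\Phi-\Delta\Phi=\big(|\nabla\Phi|^2-|\pa_t\Phi|^2\big)\Phi
\end{equation}
and conserve the scale invariant energy $E=\frac12\int_{\R^2}(|\pa_t\Phi|^2+|\nabla\Phi|^2)$. For $k\geqslant4$, Rodnianski and Sterbenz \cite{RS} found a stable set of $k$-equivariant data, of energy slightly above $4\pi k$, whose solutions become singular at a finite time $T$. A harmonic map, or \emph{bubble}, collapses, and its radius satisfies
\begin{equation}\label{RSbound}
\frac{T-t}{\sqrt{|\log(T-t)|}}\ \lesssim\ \lambda(t)\ \ll\ T-t .
\end{equation}
In this paper we remove all assumptions on the data other than smoothness, finite energy and symmetry, and we replace \eqref{RSbound} by exact asymptotics. In short:

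\begin{thm}\label{basic}
Let $k\geqslant3$. A smooth $k$-equivariant solution of \eqref{WM} of finite energy which becomes singular at time $T$ concentrates $N\geqslant1$ bubbles of alternating orientations. Their radii $\lambda_1\ll\dots\ll\lambda_N$ obey
\[
\lambda_j(t)=(\gamma_j+o(1))\frac{T-t}{|\log(T-t)|^{\beta_j}},\qquad
\beta_j=\frac{k}{2k-2}\Big(\frac{k}{k-2}\Big)^{N-j}-\frac12,
\]
where $\gamma_j$ depends only on $k$ and $N-j$. Every $N$ occurs. Every such singularity with $N=1$ is stable under small smooth equivariant perturbations of the data.
\end{thm}

Earlier work falls into two groups. The first consists of constructions. Rapha\"el and Rodnianski \cite{RR} obtained, for each $k\geqslant1$, an open set of data near a harmonic map with a sharp one-bubble rate. For $k\geqslant2$ it is $(T-t)|\log(T-t)|^{-1/(2k-2)}$, which is the case $N=1$ above. For $k=1$ the rate was refined by Kim \cite{K}, and other rates were found by Krieger, Schlag and Tataru \cite{KST} and, with smooth data, by Jeong \cite{Je}. Finite time collapse of several bubbles was known for $k=2$, by Jendrej and Krieger \cite{JK} and Krieger and Palacios \cite{KP}. For $k\geqslant3$, Hwang and Kim \cite{HK} built towers which concentrate in infinite time.

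The second group concerns arbitrary solutions. Struwe \cite{St} showed that a singularity always involves a harmonic map. The full decomposition into bubbles, known as soliton resolution, is due to Jendrej and Lawrie \cite{JL}, and for $k=1$ to Duyckaerts, Kenig, Martel and Merle \cite{DKMM}. It does not determine the signs or the rates. Jendrej, Yin and Zhao \cite{JYZ} recently proved that for $k\geqslant2$ the radiation left by a singularity is never smooth. The closest analogue of Theorem \ref{basic} is parabolic: Kim and Merle \cite{KM} classified the infinite time towers of the harmonic map heat flow with $k\geqslant3$.

To our knowledge, it was not known for any $k$ which rates are possible for general smooth data, nor whether more than one bubble can collapse in finite time when $k\geqslant3$.

\subsection{Reduction by symmetry, and the main theorem}

A map is $k$-equivariant if in polar coordinates $(r,\vartheta)$ it reads $\Phi=(\sin\phi\cos k\vartheta,\sin\phi\sin k\vartheta,\cos\phi)$ with $\phi=\phi(t,r)$. Then \eqref{WM} becomes
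\begin{equation}\label{red}
\phi_{tt}-\phi_{rr}-\frac1r\phi_r+\frac{f(\phi)}{r^2}=0,\qquad f(\phi)=\frac{k^2}{2}\sin2\phi .
\end{equation}
We normalize $\phi(t,0)=0$. \emph{Smooth} always refers to the map $\Phi$, so that $\phi$ is $r^k$ times a smooth function of $(t,r^2)$. Smooth data of finite energy give a solution which stays smooth as long as it exists in the energy space, and it can break down only at $r=0$; see \cite{ST}. The harmonic map is $I(r)=2\arctan r^k$, with energy $4\pi k$. Apart from the Cauchy theory, the only result we take from the literature is the following consequence of \cite[Theorem 1]{JL}.

\begin{thm}[Soliton resolution]\label{SR}
Let a finite energy solution of \eqref{red} blow up at a finite time $T$. There are $N\geqslant1$, signs $\iota_j=\pm1$ and continuous functions $\lambda_1,\dots,\lambda_N>0$ such that, with $\lambda_{N+1}=T-t$, as $t\to T$,
\[
\sup_{r\leqslant T-t}\Big|\phi(t,r)-\sum_{j=1}^N\iota_jI\Big(\frac r{\lambda_j(t)}\Big)\Big|
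+\int_0^{T-t}\phi_t^2\,r\,dr+\sum_{j=1}^N\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\ \to\ 0 .
\]
\end{thm}

Set $c_k=4k^2\pi^{-1}\sin(\pi/k)$ and define, for $1\leqslant j<N$,
\begin{equation}\label{const}
\begin{aligned}
\beta_N&=\frac1{2k-2},&\qquad \gamma_N&=\big(4^k\beta_N/c_k\big)^{\frac1{2k-2}},\\
\beta_j&=\frac{1+k\beta_{j+1}}{k-2},& \gamma_j&=\big(\beta_j\gamma_{j+1}^k/c_k\big)^{\frac1{k-2}} .
\end{aligned}
\end{equation}
These $\beta_j$ agree with those of Theorem \ref{basic}, whose precise form is as follows.

\begin{thm}[Classification, existence and stability]\label{main}
Let $k\geqslant3$.
\begin{enumerate}
\item[(i)] Let $\phi$ solve \eqref{red} with smooth finite energy data at $t=0$, and blow up at $T<\infty$. Then in Theorem \ref{SR} we have $\iota_{j+1}=-\iota_j$ for $j<N$, and
\begin{equation}\label{rates}
\lim_{t\to T}\frac{|\log(T-t)|^{\beta_j}}{T-t}\,\lambda_j(t)=\gamma_j,\qquad 1\leqslant j\leqslant N .
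\end{equation}
\item[(ii)] For each $N\geqslant1$ there are smooth finite energy data whose solution blows up in finite time with exactly $N$ bubbles.
\item[(iii)] Suppose that $N=1$ in {\rm(i)}. Then all smooth $k$-equivariant data of finite energy which are close enough to $(\Phi,\pa_t\Phi)(0)$ in $H^5\times H^4$ of the disc $r\leqslant T+1$ lead to finite time blowup with one bubble, and hence with the rate \eqref{rates}.
\end{enumerate}
\end{thm}

\begin{rem}
Each bubble carries energy $4\pi k$. So among smooth data with $E<8\pi k$, the set leading to blowup is open and has a single rate. This applies to all the smooth solutions of \cite{RS}. (The parameter called $\lambda$ there is the reciprocal of ours.)
\end{rem}

\begin{rem}
We prove nothing for $k=1,2$, for rough data, or without symmetry, and the topology in (iii) is stronger than those of \cite{RS,RR}. For $k=1$ the rate is not determined by $N$ \cite{RR,Je}. For $k=2$ the recursion \eqref{const} degenerates, and the classification remains open.
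\end{rem}

\begin{rem}
The preprint \cite{LYZ} asserts, for all $k\geqslant1$ and $m\geqslant2k$, the existence of smooth solutions with $\lambda(t)$ of size $(T-t)^{m/k}$ up to logarithms. For $k\geqslant3$ this is incompatible with Theorem \ref{main}. The regularity of the radiation claimed there also appears to conflict with \cite{JYZ}.
\end{rem}

\section{Notation and an outline of the proof}

\subsection{Notation}
Constants in $\lesssim$ and $O(\cdot)$ depend only on $k$ and $N$ unless stated otherwise. We write $\|\cdot\|$ for the supremum norm in space, $|\cdot|$ for the Euclidean norm on $\R^N$, and $\jt=1+|t|$. The null derivatives are $L=\pa_t+\pa_r$ and $\bL=\pa_t-\pa_r$. In the logarithmic variable the harmonic map and its derivative are
\[
Q(y)=I(e^y),\qquad J(y)=Q'(y)=k\sin Q(y)=k\sech ky,
\]
so that $Q''=f(Q)$ and $J''=f'(Q)J$. Integrals without limits are over $\R$.

\subsection{Outline}
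Equation \eqref{red} has a family of self-similar solutions which are singular on the light cone. In a suitable variable $x$ they are the translates of the kink $Q$; see \cite{BCT}. In this variable, smoothness at the cone says that the solution is even in $x$. A tower of $N$ bubbles thus becomes a chain of $N$ kinks facing its mirror image. The interaction of neighboring bubbles is the one computed in \cite{JL}. The attraction between the outermost kink and its image produces the logarithmic law.

The difficulty is that Theorem \ref{SR} gives no rate of convergence, while the forces on the inner bubbles are very small. We therefore estimate the scaling derivative $g$ of the solution, which solves the linearized equation exactly. We show that in the supremum norm $g$ is accounted for by the motion of the kinks, up to an error which is small relative to $g$ itself. The proof uses integration along characteristics, as in \cite{CT}, and a compactness argument ending in a Liouville theorem, a scheme familiar from \cite{MM}. The Liouville theorem rests on an idea of \cite{RS}: the supersymmetric companion of the linearized operator is repulsive. The paper is arranged as follows.
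\begin{itemize}
\item Section \ref{S3} introduces the variables and the decomposition.
\item Section \ref{S4} states the effective ODE system and deduces Theorem \ref{main} from it. It then derives the system from the main estimate for $g$.
\item Section \ref{S5} proves the main estimate.
\item Appendix \ref{AA} computes the interaction of the kinks, and Appendix \ref{AB} contains an elliptic lemma.
\end{itemize}

\section{The equations in similarity variables and the decomposition}\label{S3}

Translate time so that the tip of the cone under consideration is at $t=0$. In $\{r\leqslant-t\}$ put
\[
\tau=-\log|t|,\qquad \rho=\frac r{|t|}=\sech x,\qquad w(\tau,x)=\phi(t,r).
\]
Then $w$ is a smooth even function of $x\in\R$, the cone is $x=0$, and $w=O(\rho^k)$ at each time. Define
\[
g=\pa_\tau w=|t|\phi_t-r\phi_r,\qquad h=rLg=\rho\big(g_\tau+(1+\rho)g_\rho\big).
\]
Since $\pa_x^2=\rho^2(1-\rho^2)\pa_\rho^2+(\rho-2\rho^3)\pa_\rho$, equation \eqref{red} takes the equivalent forms
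\begin{align}
w_{xx}-f(w)&=\rho^2\big(g_\tau+2\rho g_\rho+g\big)\label{E0}\\
&=\rho h+\rho\tanh(x/2)\,g_x+\rho^2g\label{E1}\\
&=\rho^2\Big(\frac{1-\rho}{1+\rho}\,g_\tau+\frac{2h}{1+\rho}+g\Big).\label{E2}
\end{align}
By scale invariance $g$ solves the linearization of \eqref{red}. For $\psi=r^{1/2}g$ this reads
\begin{equation}\label{lin}
\bL L\psi=-\frac{V\psi}{r^2},\qquad V=f'(w)-\tfrac14,\qquad\text{and}\qquad h=r^{1/2}L\psi-\tfrac12g .
\end{equation}

Given signs $\iota_j$ and points $x_1<\dots<x_N<0$, define the mirror kinks by $x_{2N+1-j}=-x_j$ and $\iota_{2N+1-j}=-\iota_j$. Set
\[
Q_j=\iota_jQ(x-x_j),\qquad J_j=J(x-x_j),\qquad \cQ=\sum_{j=1}^{2N}Q_j,\qquad \ve=w-\cQ .
\]
The profile $\cQ$ is even and vanishes at infinity. For $1\leqslant j\leqslant N$ let
\[
\mu_j=2e^{x_j},\quad q_j=e^{-k(x_{j+1}-x_j)},\quad a_j=\frac{c_kq_j}{\mu_j^2},\quad s_j=-\iota_j\iota_{j+1},\quad A=\sum_{j=1}^Na_j ,
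\]
and let $q_0=0$. Thus $s_N=1$, and
\begin{equation}\label{aj}
a_N=c_k4^{-k}\mu_N^{2k-2},\qquad a_j=c_k\mu_j^{k-2}\mu_{j+1}^{-k}\quad(j<N).
\end{equation}
Since $\rho=2e^x/(1+e^{2x})$, we have, uniformly in the cone,
\begin{equation}\label{phys}
\cQ-\sum_{j=1}^N\iota_jI\Big(\frac r{|t|\mu_j}\Big)\to0\qquad\text{as }\mu_N\to0 .
\end{equation}

Fix $Z\in C_c^\infty(\R)$ with $\int ZJ=1$, and write $Z_j=Z(x-x_j)$. We impose
\begin{equation}\label{orth}
\int\ve Z_j\,dx=0,\qquad 1\leqslant j\leqslant N .
\end{equation}
When $\|\ve\|+\sum q_j$ is small, the Jacobian of these conditions in $(x_j)$ is close to $\operatorname{diag}(\iota_j)$. By the implicit function theorem, \eqref{orth} can then be achieved by a locally unique change of the $x_j$ of size $O(\|\ve\|)$, which depends smoothly on $w$. Writing $x_j'=dx_j/d\tau$ and differentiating \eqref{orth}, we get
\begin{equation}\label{xdot}
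\iota_jx_j'=-\int gZ_j\,dx+O(\|\ve\|)|x_j'|+\sum_{i\leqslant 2N,\ i\neq j}O\big(e^{-k|x_i-x_j|}\big)|x_i'| .
\end{equation}
The quality of the decomposition is measured by
\[
d(\tau)=\|\ve\|+\sum_{j=1}^N\big(q_j+\mu_j|x_j'|\big).
\]

\begin{lem}\label{dec}
Let $\phi$ be a smooth finite energy solution blowing up at $t=0$. The decomposition with \eqref{orth} is defined on some interval $[\tau_0,\infty)$, with the signs of Theorem \ref{SR}. Moreover $d(\tau)\to0$ and $\lambda_j/(|t|\mu_j)\to1$.
\end{lem}

\begin{proof}
Everything except $\mu_j|x_j'|\to0$ follows from Theorem \ref{SR} and \eqref{phys}. Multiply \eqref{xdot} by $\mu_j$. As $k>1$, the error terms are $o(1)\max_{i\leqslant N}\mu_i|x_i'|$. On the support of $Z_j$ we have $\rho\simeq\mu_j$, so Cauchy--Schwarz gives
\[
\mu_j\int|gZ_j|\,dx\lesssim\Big(\int_0^{|t|}\phi_t^2\,r\,dr\Big)^{1/2}+\mu_jE^{1/2}\to0 .\qedhere
\]
\end{proof}

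We shall need our estimates both for a given singular solution and inside a bootstrap argument. The next definition covers the two situations.

\begin{defn}\label{adm}
Let $\phi$ be a smooth solution, decomposed as above on $[\tau_0,\tau]$, and let
\[
D=\big(\|g_{xx}-f'(w)g\|+\|\rho g_\tau\|\big)\big|_{\tau_0}<\infty .
\]
For $G,\eta>0$, the pair $(\tau,G)$ is \emph{$\eta$-admissible} if
\begin{enumerate}
\item[(a)] $d(\sigma)\leqslant\eta$ for $\max(\tau_0,\tau-\eta^{-1})\leqslant\sigma\leqslant\tau$;
\item[(b)] $\|g(\sigma)\|\leqslant Ge^{(\tau-\sigma)/4}$ for $\tau_0\leqslant\sigma\leqslant\tau$;
\item[(c)] $De^{-(\tau-\tau_0)/2}\leqslant\eta G$.
\end{enumerate}
In estimates at an admissible pair, $\eta$ is small, and $o(X)$ is a quantity bounded by $\delta(\eta)X$. Here $\delta$ depends only on $k,N,\eta$ and tends to $0$ with $\eta$.
\end{defn}

\section{The effective dynamics and the proof of the main theorem}\label{S4}

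Let $\kappa=\int e^{2y}J^2dy=2\pi/\sin(\pi/k)$, so that $c_k=8k^2/\kappa$. Let $C_0=2Nk$, and define
\[
\bar g=\pa_\tau\cQ=-\sum_{j=1}^{2N}\iota_jx_j'J_j,\qquad
p_j=-\frac{\iota_j}{\kappa\mu_j^2}\int\rho^2\,\frac{1-\rho}{1+\rho}\,gJ_j\,dx\quad(j\leqslant N).
\]
The quantity $p_j$ is a corrected velocity of the $j$-th kink.

\begin{prop}[The effective system]\label{ODE}
At an $\eta$-admissible pair $(\tau,G)$ we have $|p|\lesssim G$ and
\begin{align}
x_j'&=p_j+o(G),\label{O1}\\
p_j'&=p_j-p_j^2+s_ja_j+o(G+G^2+A),\label{O2}\\
\|g-\bar g\|&=o(G),\qquad \|g\|\leqslant C_0|p|+o(G),\label{O3}\\
\|\ve/\rho\|&\lesssim o(G)+\textstyle\sum_j\mu_ja_j .\label{O4}
\end{align}
\end{prop}

We also record the exact identity
\begin{equation}\label{O5}
a_j'=\big((k-2)x_j'-kx_{j+1}'\big)a_j,\qquad x_{N+1}'=-x_N' .
\end{equation}
We first prove Theorem \ref{main} from Proposition \ref{ODE}, and then derive the proposition.

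\subsection{Proof of the classification}\label{S41}

Let $\phi$ and $\tau_0$ be as in Lemma \ref{dec}, and put
\[
G(\tau)=e^{-\tau/4}+\sup_{\tau_0\leqslant\sigma\leqslant\tau}e^{-(\tau-\sigma)/4}\|g(\sigma)\| .
\]
The pair $(\tau,G(\tau))$ is $\eta(\tau)$-admissible with $\eta(\tau)\to0$. So in this subsection $o(\cdot)$ refers to $\tau\to\infty$. As $e^{\tau/4}G$ is nondecreasing, we can absorb the error in \eqref{O3}. For every large $\tau_1$ and $\tau\geqslant\tau_1$ this gives
\begin{equation}\label{Gp}
G(\tau)\leqslant2C_0\sup_{\tau_1\leqslant\sigma\leqslant\tau}e^{-(\tau-\sigma)/4}|p(\sigma)|+C(\tau_1)e^{-\tau/4}.
\end{equation}
We also know from \eqref{aj} that $a_N\to0$.

\begin{lem}\label{entire}
Let $\nu\in\{0,1\}$ and $s=\pm1$. If $(p,a)$ is a bounded solution on $\R$ of $p'=\nu p-p^2+sa$, $a'=(k-2)pa$ with $a\geqslant0$, then $a\equiv0$.
\end{lem}

\begin{proof}
Otherwise $a>0$ everywhere. The bounded function $m=a^{1/(k-2)}$ satisfies $m'=pm$ and $(m'-\nu m)'=sm^{k-1}$. Thus $m'-\nu m$ is bounded and strictly monotone, and $m^{k-1}$ is integrable. Being Lipschitz, $m$ tends to $0$ at $\pm\infty$. Then so does $m'-\nu m=(p-\nu)m$, a contradiction.
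\end{proof}

\emph{Step 1: $\Omega=|p|+\sqrt A$ is bounded.} We use a doubling argument in the manner of \cite{PQS}. Suppose $\Omega$ is unbounded, and let $\sigma_n$ be the first time after $\tau_1$ at which $\Omega=2^n$. Since $\sigma_n\to\infty$, we have $2^n(\sigma_{n+1}-\sigma_n)\to\infty$ along a subsequence. On $[\tau_1,\sigma_{n+1}]$ we have $\Omega+G\lesssim2^n$ by \eqref{Gp}. By \eqref{O1}, \eqref{O2} and \eqref{O5}, a subsequence of $(2^{-n}p,4^{-n}a)(\sigma_n+2^{-n}\,\cdot\,)$ converges locally uniformly to a nonzero bounded solution on $\R$ of
\[
p_j'=-p_j^2+s_ja_j\quad(j\leqslant N),\qquad a_j'=\big((k-2)p_j-kp_{j+1}\big)a_j\quad(j<N),\qquad a_N=0 .
\]
The only solution of $p'=-p^2$ defined on $\R$ is zero, so $p_N=0$. Lemma \ref{entire} gives $a_{N-1}=0$, hence $p_{N-1}=0$, and so on. The limit is therefore zero, a contradiction. Thus $\Omega$ is bounded, and so is $G$ by \eqref{Gp}.

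\emph{Step 2: $G+A\to0$.} We show by descending induction that $a_j,p_j\to0$. For $j=N$ we know $a_j\to0$. If $j<N$ and $p_{j+1}\to0$, every limit of translates of $(p_j,a_j)$ solves the system of Lemma \ref{entire} with $\nu=1$, so again $a_j\to0$. Hence $p_j'=p_j-p_j^2+o(1)$. Fix $0<\delta<1$. If $p_j\leqslant-\delta$ at a late time, then $p_j\to-\infty$, contrary to Step 1. If $p_j\geqslant\delta$ at a late time, this persists, so eventually $x_j'\geqslant\delta/2$, contrary to $x_j<0$. Thus $p_j\to0$. Finally, $G\to0$ by \eqref{Gp}.

\emph{Step 3: $G=O(A)$ and $x_j'=-s_ja_j+o(A)$.} By \eqref{O5} and Step 2, $a_j'=o(a_j)$. For $\tau_1$ large and $\sigma,\tau\geqslant\tau_1$ we therefore have $A(\sigma)\leqslant e^{|\tau-\sigma|/8}A(\tau)$. In particular $e^{-\tau/4}=o(A)$. The bounded function $z_j=p_j+s_ja_j$ solves $z_j'=z_j+o(G+A)$, so
\begin{equation}\label{zj}
|z_j(\tau)|\leqslant o(1)\int_\tau^\infty e^{\tau-\sigma}(G+A)(\sigma)\,d\sigma .
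\end{equation}
For $\delta>0$ let $M_\delta=\sup_{\tau\geqslant\tau_1}|p|/(A+\delta)<\infty$. By \eqref{Gp}, $G\leqslant2C_0M_\delta(A+\delta)+C(\tau_1)A$. If $\tau_1$ is large, independently of $\delta$, then \eqref{zj} gives
\[
|p|\leqslant A+|z|\leqslant\tfrac12M_\delta(A+\delta)+C'(\tau_1)A .
\]
So $M_\delta$ is bounded as $\delta\to0$, and $G=O(A)$. Now \eqref{zj} gives $z=o(A)$, and the claim follows from \eqref{O1}.

\emph{Step 4: $A=O(1/\tau)$.} By Step 3 and \eqref{O5},
\begin{equation}\label{LV}
\frac{a_j'}{a_j}=-(k-2)s_ja_j+ks_{j+1}a_{j+1}+o(A)\quad(j<N),\qquad \frac{a_N'}{a_N}=-(2k-2)a_N+o(A).
\end{equation}
Let $Y=\sum_j(4k)^{2j}s_ja_j$ and $\hat a_j=(4k)^ja_j$. Then
\[
Y'\leqslant-\sum_{j\leqslant N}\hat a_j^2+\frac14\sum_{j<N}\hat a_j\hat a_{j+1}+o(A^2)\leqslant-\tfrac12\sum_{j\leqslant N}a_j^2
\]
for large $\tau$. Since $Y\to0$, we get $Y\gtrsim\int_\tau^\infty A^2>0$. Since $Y\lesssim A$, we also get $-Y'\gtrsim Y^2$, and so $Y=O(1/\tau)$. By \eqref{LV}, $|A'|\lesssim A^2$. Hence $A$ is comparable to $A(\tau)$ on an interval $[\tau,\tau+c/A(\tau)]$, and $A(\tau)\lesssim\int_\tau^\infty A^2=O(1/\tau)$.

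\emph{Step 5: the signs and the rates.} The functions $b_j=\tau a_j$ are positive and bounded. By \eqref{LV},
\[
\frac{d\log b_N}{d\log\tau}=1-(2k-2)b_N+o(1),
\]
which forces $b_N\to\beta_N$. Suppose $s_{j+1}=1$ and $b_{j+1}\to\beta_{j+1}$. Then
\[
\frac{d\log b_j}{d\log\tau}=1+k\beta_{j+1}-(k-2)s_jb_j+o(1).
\]
If $s_j=-1$, then $b_j$ is unbounded. So $s_j=1$, and $b_j\to\beta_j$. By induction the signs alternate and $\tau a_j\to\beta_j$ for all $j$. Solving \eqref{aj} for $\mu_N,\dots,\mu_1$ gives $\tau^{\beta_j}\mu_j\to\gamma_j$. This proves Theorem \ref{main}(i).\qed

\subsection{Proof of existence and stability}

Both proofs are topological shooting arguments of the kind used in \cite{CMM}. Fix $N$ and alternating signs, so that all $s_j=1$. Let
\[
b_j=\tau a_j,\quad y_j=\tau(p_j+a_j),\quad \theta_j=(4k)^{-j},\quad\theta=\theta_{N+1},\quad K=4C_0(1+|\beta|).
\]
We call a smooth solution \emph{prepared at $\tau$} if $(\tau,K/\tau)$ is $\eta$-admissible and $|b_j-\beta_j|\leqslant\theta_j$ for all $j\leqslant N$. In this subsection $o(1)$ is a quantity which is as small as we wish if $\eta$ is small and then $\tau_1$ is large.

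\begin{lem}\label{trap}
Let $\eta$ be small and then $\tau_1$ large. If a solution is prepared at $\tau_1$, one of the following holds.
\begin{enumerate}
\item There is a first time $\tau_e\geqslant\tau_1$ with $|y(\tau_e)|\geqslant\theta$. The solution is smooth and prepared up to $\tau_e$, and $(|y|^2)'(\tau_e)>0$ if $|y(\tau_e)|=\theta$.
\item The solution blows up at the tip of the cone with exactly $N$ bubbles.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a time $\tau\geqslant\tau_1$ at which the solution is prepared and $|y|\leqslant\theta$. Then $|p|\leqslant(1+|\beta|)/\tau$, so $\|g\|\leqslant K/(2\tau)$ by \eqref{O3}. By \eqref{aj}, $\mu_j\simeq\tau^{-\beta_j}$. With \eqref{O4} this gives $d\lesssim1/\tau$, so $d\leqslant\eta/2$. Since $e^{\tau/4}/\tau$ is increasing, admissibility persists beyond $\tau$.

Next, $\tau x_j'=y_j-b_j+o(1)$. So \eqref{O5} and \eqref{const} give, for $j<N$,
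\begin{align*}
\frac{d\log b_j}{d\log\tau}&=-(k-2)(b_j-\beta_j-y_j)+k(b_{j+1}-\beta_{j+1}-y_{j+1})+o(1),\\
\frac{d\log b_N}{d\log\tau}&=-(2k-2)(b_N-\beta_N-y_N)+o(1).
\end{align*}
As $k\theta_{j+1}+2k\theta\leqslant\frac34\theta_j$, the quantity $|b_j-\beta_j|$ is strictly decreasing when it equals $\theta_j$. Also \eqref{O2} gives $y'=y+o(1)$, so $(|y|^2)'>0$ when $|y|=\theta$.

Thus the solution stays prepared while it is smooth and $|y|\leqslant\theta$. It cannot blow up at a finite value of $\tau$ during this period. Indeed, $\mu_1$ would be bounded below, so that $|\phi|\leqslant\pi/4$ on a fixed neighborhood of the axis, contrary to Theorem \ref{SR}. Finally, if $|y|<\theta$ for all $\tau\geqslant\tau_1$, then $d\to0$, and (2) holds by \eqref{phys}.
\end{proof}

The strict inequality in (1) has the usual consequence. Among solutions prepared at $\tau_1$, case (1) is an open condition, and $\tau_e$ and $y(\tau_e)$ depend continuously on the data and on the tip.

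\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}]
Take $\tau_0=\tau_1$ large, and choose the $x_j$ so that $a_j=\beta_j/\tau_0$. For $\xi\in\R^N$ with $|\xi|\leqslant2\theta$, prescribe at $\tau_0$
\[
w=\cQ,\qquad g=-\sum_{j=1}^{2N}\iota_jv_jJ_j,\qquad v_j=-v_{2N+1-j}=\frac{\xi_j-\beta_j}{\tau_0}\quad(j\leqslant N).
\]
These functions are smooth and even in $x$, so they are smooth in $\rho$ up to $\rho=1$. Since $e^x=\rho/(1+\sqrt{1-\rho^2})$ for $x\leqslant0$, they equal $\rho^k$ times smooth functions of $\rho^2$ near the axis. They therefore define smooth Cauchy data in the cone. We extend these, continuously in $\xi$, to smooth data of finite energy.

At $\tau_0$ we have $\ve=0$, $x_j'=v_j$, $d\lesssim1/\tau_0$ and $\|g\|\leqslant K/\tau_0$. To estimate $D$, let $\cI=f(\cQ)-\cQ_{xx}$. By \eqref{A2},
\[
|g_{xx}-f'(\cQ)g|\lesssim\tau_0^{-1}\max_jq_j .
\]
By \eqref{E0}, $\rho g_\tau=-\cI/\rho-\rho(2\rho g_\rho+g)$. Here $\rho g_\rho=-g_x/\tanh x$ and $g_x(0)=0$, so $|\rho g_\rho|+|g|\lesssim\tau_0^{-1}\sum J_j$. Together with \eqref{A1} this gives $\|\rho g_\tau\|\lesssim\mu_N/\tau_0$. Hence $D\leqslant\eta K/\tau_0$, and the solution is prepared at $\tau_0$. By \eqref{O1}, $y(\tau_0)=\xi+o(1)$.

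Suppose case (1) of Lemma \ref{trap} held for all $\xi$. Then $\xi\mapsto y(\tau_e)/|y(\tau_e)|$ would map the ball $|\xi|\leqslant2\theta$ continuously to the unit sphere. On the boundary $\tau_e=\tau_0$, so there the map would be homotopic to $\xi/|\xi|$. This is impossible, so case (2) holds for some $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(iii)}]
Let $\phi$ blow up at $t=0$ with $N=1$; we drop the index $j$. Section \ref{S41} gives $b\to\beta$, $y\to0$ and, by \eqref{Gp}, $\limsup\tau G(\tau)\leqslant2C_0\beta<K$. So $\phi$ is prepared at all large $\tau_1$, with strict inequalities, and $y=o(1)$ afterwards.

These conditions at $\tau_1$ involve at most three derivatives of the solution on a compact set before the blowup time. By continuous dependence in $H^5\times H^4$, there is $\delta>0$ with the following property. Every solution with data near those of $\phi$, viewed in any cone with tip $T'\in[-\delta,\delta]$, is prepared at $\tau_1$ and has $|y(\tau_1)|<\theta$.

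Consider $\phi$ itself in the cone with tip $T'=\pm\delta$, and mark the corresponding quantities with tildes. As $\phi$ blows up at $0$ and not at $T'$, case (1) of Lemma \ref{trap} holds. Let $t<0$ be the exit time. We claim that $\tilde y$ and $T'$ have opposite signs at this time. With $\nu=T'/|t|$ we have
\[
\tilde g=(T'-t)\phi_t-r\phi_r=(1+\nu)g+\nu\,r\phi_r .
\]
The radii $\lambda=|t|\mu$ and $\tilde\lambda=(T'-t)\tilde\mu$ both equal, up to factors $1+o(1)$, the first $r$ at which $|\phi|=\pi/2$. Integrate the identity against $Z(\log(r/\lambda))\,dr/r$. We use \eqref{O1} and \eqref{O3} for $g$ and $\tilde g$, and an integration by parts for $r\phi_r$. The result is
\[
\tilde p=(1+\nu)p-(1+o(1))\nu+o(1)(\tau^{-1}+\tilde\tau^{-1}).
\]
Thus $|\nu|\lesssim\tau^{-1}+\tilde\tau^{-1}$. Consequently $\tilde\tau=\tau+o(1)$ and $\tilde b=b+o(1)$, and so
\[
\tilde y=-(1+o(1))\tau\nu+o(1).
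\]
As $|\tilde y|=\theta$, the claim follows.

For data close to those of $\phi$, the tips $\pm\delta$ still lead to exits with opposite signs. For such data, the tips in $[-\delta,\delta]$ leading to $y(\tau_e)=\theta$ and to $y(\tau_e)=-\theta$ form two disjoint, nonempty, relatively open sets. Some tip lies in neither, and for it case (2) holds.
\end{proof}

\subsection{Derivation of the effective system}

Proposition \ref{ODE} follows from the next estimate, which is proved in Section \ref{S5}.

\begin{prop}[Main estimate]\label{tech}
At an $\eta$-admissible pair $(\tau,G)$,
\begin{equation}\label{ME}
\max_j|x_j'|+\|h\|\lesssim G,\qquad \sup_{x\leqslant0}\big(|g-\bar g|+|h-\bar g_x|\big)=o(G).
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{ODE}]
\emph{The remainder.} Let $\cI=f(\cQ)-\cQ_{xx}$ and $\mathcal N=f(w)-f(\cQ)-f'(\cQ)\ve=O(\ve^2)$. Then
\begin{equation}\label{exp}
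w_{xx}-f(w)=\ve_{xx}-f'(\cQ)\ve-\cI-\mathcal N .
\end{equation}
Let $S_1=\rho\tanh(x/2)(g-\bar g)$, and write the right side of \eqref{E1} as $S_0+\pa_xS_1$. For $x\leqslant0$, \eqref{ME} gives $S_1=o(\rho G)$ and
\[
S_0=\rho\big(1+\tanh(x/2)\big)\bar g_x+\rho^2\bar g+o(\rho G).
\]
There we have $1+\tanh(x/2)\lesssim\rho$ and $\rho(|\bar g|+|\bar g_x|)\lesssim\mu_NG$. By parity, $|S_0|+|S_1|=o(\rho G)$ on all of $\R$. We apply Lemma \ref{ell}, use \eqref{A1} for $\cI$, and absorb $|\mathcal N|\lesssim\eta|\ve|$. This proves \eqref{O4}. Since $\mu_j^2a_j=c_kq_j\lesssim\eta$, it follows that
\begin{equation}\label{eps2}
\ve^2\leqslant\rho^2\,o(G^2+A).
\end{equation}

\emph{The force.} Pair \eqref{exp} with $J_j$, $j\leqslant N$. Note that $\rho^2\leqslant\mu_j^2e^{2(x-x_j)}$, and that $e^{2y}J(y)$ is integrable because $k\geqslant3$. So \eqref{eps2} gives $\int|\mathcal N|J_j=\mu_j^2\,o(G^2+A)$. The terms linear in $\ve$ contribute $\int\ve(f'(Q_j)-f'(\cQ))J_j$, which is $O(\eta(q_j+q_{j-1}))$ by \eqref{A2}. Both $o(q_j)$ and $O(q_{j-1})$ are $o(\mu_j^2A)$. Hence \eqref{A3} yields
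\begin{equation}\label{force}
\int\big(w_{xx}-f(w)\big)J_j\,dx=\kappa\mu_j^2\big(\iota_{j+1}a_j+o(G^2+A)\big).
\end{equation}

\emph{The inertial terms.} Let $m(\rho)$ be $1$, $(1+\rho)^{-1}$ or $(1-\rho)/(1+\rho)$. On bounded sets of $y=x-x_j$ we have $\rho^2m/\mu_j^2=e^{2y}+o(1)$. On the same sets, \eqref{ME} gives $g=-\iota_jx_j'J(y)+o(G)$ and $h=-\iota_jx_j'J'(y)+o(G)$. Everywhere $|g|+|h|\lesssim G$. Since $\int e^{2y}JJ'=-\kappa$, dominated convergence gives
\begin{equation}\label{mom}
\begin{aligned}
\int\rho^2m\,gJ_j&=\kappa\mu_j^2\big(-\iota_jx_j'+o(G)\big),\\
\int\rho^2m\,hJ_j\ \text{ and }\int\rho^2m\,g\,\pa_xJ_j&=\kappa\mu_j^2\big(\iota_jx_j'+o(G)\big).
\end{aligned}
\end{equation}
The first line proves \eqref{O1} and $|p|\lesssim G$. With \eqref{ME} it also proves \eqref{O3}. Now let $P_j=-\iota_j\kappa\mu_j^2p_j$ be the integral in the definition of $p_j$. By \eqref{E2},
\[
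P_j'=\int\big(w_{xx}-f(w)\big)J_j-\int\rho^2\Big(\frac{2h}{1+\rho}+g\Big)J_j-x_j'\int\rho^2\frac{1-\rho}{1+\rho}\,g\,\pa_xJ_j .
\]
Inserting \eqref{force} and \eqref{mom}, and using $\mu_j'=x_j'\mu_j$, we find
\[
p_j'=s_ja_j+x_j'+(x_j')^2-2x_j'p_j+o(G+G^2+A).
\]
In view of \eqref{O1}, this is \eqref{O2}.
\end{proof}

\section{A Liouville theorem and the proof of the main estimate}\label{S5}

For $\ell>0$ let $\cD_\ell=\{(t,r):r>0,\ t\leqslant-|r-\ell|\}$, the causal past of the point $(0,\ell)$. The equations in the next lemma are an integrated form of \eqref{lin} with no incoming radiation.

\begin{lem}[Liouville theorem]\label{liou}
Let $\Theta(r)$ be either $0$ or $I(r/\ell_0)$ for some $\ell_0>0$, and let $V=f'(\Theta)-\frac14$. Let $\psi=r^{1/2}g$ be continuous on $\cD_\ell$, with $|g|\leqslant C\jt^{1/4}$ and
\begin{equation}\label{IE}
\psi(t,r)=\int_0^r\Psi(t-r+s,s)\,ds,\qquad \Psi(t,r)=-\int_r^\infty V(s)\,\psi(t+r-s,s)\,\frac{ds}{s^2}.
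\end{equation}
Then $g$ is a constant multiple of $\sin\Theta$.
\end{lem}

\begin{proof}
By scaling take $\ell=1$, so that $r\leqslant\jt$ on $\cD_1$. The hypotheses are preserved by backward translation in $t$. After convolving in $t$ with a one-sided mollifier, we may assume that all $t$-derivatives of $g$ satisfy them too. Constants in this proof may depend on $g$ and $\Theta$. Now $\psi$ is smooth, and
\[
L\psi=\Psi,\qquad \bL\Psi=-V\psi/r^2,\qquad |\Psi|+|\Psi_t|\lesssim r^{-1/2}\jt^{1/4}.
\]

\emph{Bounds near the axis.} For $t\leqslant-1$ and $r\leqslant1$, the equation gives $(r\pa_r)^2g-k^2g=O(r^2\jt^{1/4})$. Since $g$ is bounded and $k>2$, the functions $g$, $r\pa_rg$ and $(r\pa_r)^2g$ are $O(r^2\jt^{1/4})$. The same holds for $g_t$.

\emph{Bounds for large $r$.} We have $\bL L\Psi=-L(V\psi/r^2)=O(r^{-5/2}\jt^{1/4})$. Moreover $L\Psi=2\Psi_t-\bL\Psi$ tends to $0$ in the past along each line $t+r=\text{const}$. Integrating along these lines gives $|L\Psi|\lesssim r^{-3/2}\jt^{1/4}$. Hence $|\Psi_t|\lesssim\min(r^{-1/2},r^{-3/2})\jt^{1/4}$, and the first formula in \eqref{IE} gives $|\psi_t|\lesssim\jt^{1/4}$.

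\emph{The companion equation.} Following \cite{RS}, set
\[
\chi=\psi_r-\frac{\frac12+k\cos\Theta}{r}\,\psi=r^{1/2}\Big(g_r-\frac{k\cos\Theta}{r}\,g\Big).
\]
Using $r\Theta'=k\sin\Theta$, one computes
\[
\bL L\chi+U\chi=0,\qquad U=\frac{k^2+\frac34+2k\cos\Theta}{r^2}>0,\qquad U'\leqslant-\frac{2U}r .
\]
Since $\psi_r=\Psi-\psi_t$, the bounds above show that
\begin{align*}
|\chi|+r|L\chi|&\lesssim r^{3/2}\jt^{1/4}&&(r\leqslant1,\ t\leqslant-1),\\
|\chi|+r^{3/2}|L\chi|&\lesssim\jt^{1/4}&&(r\geqslant1).
\end{align*}
Multiplying the equation by $2L\chi$ gives
\begin{equation}\label{mor}
\bL\big((L\chi)^2\big)+L(U\chi^2)=U'\chi^2\leqslant-\frac{2U\chi^2}r .
\end{equation}
Put $v=t+r$ and $\xi=t-r$, so that $L=2\pa_v$ and $\bL=2\pa_\xi$. For $v\leqslant1$ define the flux
\[
\cF(v)=\int_{-\infty}^{\min(v,-1)}U\chi^2\,d\xi .
\]
We integrate \eqref{mor} in $\xi$. The boundary terms vanish on the axis and at $\xi=-\infty$, and the one at $\xi=-1$ has the favorable sign. So
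\[
\cF'(v)\leqslant-\int_{-\infty}^{\min(v,-1)}\frac{U\chi^2}r\,d\xi\leqslant0 .
\]
For $v\leqslant-2$, the bounds on $\chi$ give $\cF(v)\lesssim|v|^{1/2}$, and they show that the region $r\geqslant|v|$ contributes $O(|v|^{-1/2})$ to $\cF(v)$. Therefore
\[
\cF\leqslant-|v|\cF'+C|v|^{-1/2},\qquad\text{that is,}\qquad\big(\cF/|v|\big)'\leqslant C|v|^{-5/2}.
\]
Integrating from $-\infty$, we obtain $\cF(v)\lesssim|v|^{-1/2}$. As $\cF$ is nonnegative and nonincreasing, it vanishes identically. So $\chi=0$.

It follows that $g=c(t)\sin\Theta$ if $\Theta\neq0$, and $g=c(t)r^k$ if $\Theta=0$. The equation gives $c''=0$. The bound $|g|\lesssim\jt^{1/4}$ makes $c$ constant in the first case. Applied at $r=|t|$, it makes $c$ zero in the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tech}]
The bound $|x_j'|\lesssim G$ follows from \eqref{xdot}.

\emph{Step 1: an integral equation.} Extend $w$, $g$ and the $x_j$ to times $\sigma<\tau_0$ by freezing their values at $\tau_0$, as functions of $x$. Condition (b) of Definition \ref{adm} then holds for all $\sigma\leqslant\tau$. In the frozen region $r^{1/2}L\psi$ is bounded, and
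\[
\bL L\psi+V\psi/r^2=-r^{-3/2}\big(g_{xx}-f'(w)g\big)=O(Dr^{-3/2}).
\]
Across the time $\tau_0$ the function $\psi$ is continuous, and $L\psi$ jumps by $r^{-1/2}\rho g_\tau=O(Dr^{-1/2})$. Let $t_0=-e^{-\tau_0}$. For $t\geqslant t_0$, the line $t+r=\text{const}$ through a point $(t,r)$ of the cone meets the time $t_0$ at a radius $r_0$ with $r/r_0\leqslant|t|/|t_0|$. We integrate \eqref{lin} along this line from past infinity, and use condition (c). At all times $\sigma\leqslant\tau$ we get
\begin{equation}\label{rep}
L\psi(t,r)=-\int_r^\infty(V\psi)(t+r-s,s)\,\frac{ds}{s^2}+r^{-1/2}\,O\big(\eta Ge^{(\tau-\sigma)/2}\big).
\end{equation}
Since $\psi$ vanishes on the axis, also
\begin{equation}\label{rep2}
\psi(t,r)=\int_0^rL\psi(t-r+s,s)\,ds .
\end{equation}
In \eqref{rep} we have $|t+r-s|/|t|\leqslant s/r$. So at time $\tau$, condition (b) bounds the integrand by $CG(s/r)^{1/4}s^{-3/2}$. Thus $|L\psi|\lesssim Gr^{-1/2}$, and $\|h\|\lesssim G$ by \eqref{lin}.

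\emph{Step 2: compactness.} Suppose that the second estimate in \eqref{ME} fails. Then there are $\delta>0$, a sequence of solutions with $\eta_n$-admissible pairs $(\tau_n,G_n)$, $\eta_n\to0$, and points $(t_n,r_n)$ at time $\tau_n$ where
\begin{equation}\label{contra}
|g-\bar g|+|h-\bar g_x|\geqslant\delta G_n\qquad(\text{with }x\leqslant0).
\end{equation}
We pass to subsequences freely. Set
\[
g_n(t,r)=G_n^{-1}g(t_n+r_nt,r_nr),\qquad \psi_n=r^{1/2}g_n,\qquad V_n(t,r)=V(t_n+r_nt,r_nr).
\]
Let $R_n=|t_n|/r_n\to R\in[1,\infty]$. These functions are defined on $\cD_\ell$ for all $\ell\leqslant R_n$, and $|g_n|\leqslant\jt^{1/4}$. We work on $\cD=\cD_1$ if $R<\infty$, and on $\cD=\bigcup_\ell\cD_\ell$ if $R=\infty$.

The radii $|t|\mu_j$ of the bubbles have $t$-derivative $\mu_j(x_j'-1)$. By condition (a), this tends to $0$ uniformly on bounded intervals of rescaled time. So the rescaled radii converge to constants $\ell_j\in[0,\infty]$. At most one $\ell_j$ lies in $(0,\infty)$, and all of them vanish if $R<\infty$. Let $\Theta=I(r/\ell_j)$ if there is such an index $j$, and $\Theta=0$ otherwise. By (a) and \eqref{phys}, $V_n\to f'(\Theta)-\frac14$ pointwise and boundedly, because $f'$ is even and $\pi$-periodic.

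By \eqref{rep} and \eqref{rep2},
\[
\psi_n(t,r)=-\int_0^r\!\!\int_s^\infty(V_n\psi_n)(t-r+2s-s',s')\,\frac{ds'}{s'^2}\,ds+O\big(\eta_nr^{1/2}(\jt+r)^{1/2}\big).
\]
The double integral is an area integral over the characteristic half-strip with corner $(t,r)$. Its integrand is dominated by the integrable function $Cs'^{-3/2}(\jt+r+s')^{1/4}$. Let $\jt^{-1/4}g_n$ converge weak-$*$ in $L^\infty$. The formula then shows that $\psi_n$ converges at every point of $\cD$ to a continuous function $\psi_\infty=r^{1/2}g_\infty$. By dominated convergence in \eqref{rep}, $L\psi_n$ converges pointwise as well, and $\psi_\infty$ satisfies \eqref{IE}.

Lemma \ref{liou} now gives $g_\infty=c\,k\sin\Theta$ for a constant $c$. By \eqref{lin}, the rescaled $h/G_n$ converges pointwise to $r\pa_rg_\infty$.

If $\Theta=0$, then $g/G_n$ and $h/G_n$ tend to $0$ at $(t_n,r_n)$. So do $\bar g/G_n$ and $\bar g_x/G_n$, because the distance in $x$ from this point to every kink tends to infinity. This contradicts \eqref{contra}.

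If $\Theta=I(r/\ell_j)$, then $R=\infty$. At time $\tau_n$ we have $g/G_n\to cJ(y)$ and $h/G_n\to cJ'(y)$ pointwise, where $y=x-x_j$ converges to $\log(r/\ell_j)$. Hence $G_n^{-1}\int gZ_j\to c$, and \eqref{xdot} gives $-\iota_jx_j'/G_n\to c$. So $\bar g/G_n$ and $\bar g_x/G_n$ have the same limits as $g/G_n$ and $h/G_n$ at $(t_n,r_n)$. This again contradicts \eqref{contra}.
\end{proof}

\appendix

\section{The interaction of the kinks}\label{AA}

Assume $q_j\leqslant\eta$ for all $j\leqslant N$. Write $J_*=\sum_{i\leqslant2N}J_i$ and $\cI=f(\cQ)-\sum_if(Q_i)$.

\begin{lem}
For $1\leqslant j\leqslant N$,
\begin{gather}
|\cI|\lesssim\rho\sum_{i\leqslant N}\mu_ia_i,\label{A1}\\
|f'(\cQ)-f'(Q_j)|J_j\lesssim(q_j+q_{j-1})J_*,\label{A2}\\
-\int\cI J_j\,dx=8k^2\iota_{j+1}q_j+o(q_j)+O(q_{j-1}).\label{A3}
\end{gather}
\end{lem}

\begin{proof}
We use $|\sin Q_i|=J_i/k$, the bound $J_iJ_l\lesssim e^{-k|x_i-x_l|}$, and the identity
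\begin{equation}\label{trig}
f(a+b)-f(a)-f(b)=-2k^2\sin a\,\sin b\,\sin(a+b).
\end{equation}
By induction on the number of kinks, \eqref{trig} gives $|\cI|\lesssim J_*\sum_{i<l}J_iJ_l$. Let $x\leqslant0$. For $i\leqslant N$ and $l>i$ we have $J_iJ_l\lesssim q_ie^{x-x_i}\lesssim\rho q_i/\mu_i$. A pair of mirror kinks contributes no more than its reflection. This proves \eqref{A1}, since $\cI$ is even.

Put $\Sigma=\cQ-Q_j$. Then $|f'(\cQ)-f'(Q_j)|=2k^2|\sin\Sigma\,\sin(\Sigma+2Q_j)|\lesssim J_*\sum_{i\neq j}J_i$, which gives \eqref{A2}.

For \eqref{A3}, we apply \eqref{trig} to $Q_j$ and $\Sigma$:
\[
-\cI J_j=J_j^3\sin2\Sigma+k^2J_j\sin2Q_j\,\sin^2\Sigma-\Big(f(\Sigma)-\sum_{i\neq j}f(Q_i)\Big)J_j .
\]
The last term is bounded by a sum of products $J_*J_iJ_lJ_j$ with $i,l,j$ distinct. Three kinks span at least two gaps, one of which is adjacent to $x_j$. So its integral is $O(\eta(q_j+q_{j-1}))$. The middle term is $O(J_j^2\sum_{i\neq j}J_i^2)$, and its integral is $o(q_j+q_{j-1})$. For the first term, with $y=x-x_j$,
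\[
\big|\sin2\Sigma-4\iota_{j+1}q_je^{ky}\big|\lesssim q_j^2e^{2ky}+(\eta q_j+q_{j-1})e^{k|y|}.
\]
Since $\int J^3e^{ky}dy=2k^2$, we obtain \eqref{A3}.
\end{proof}

\section{A weighted elliptic lemma}\label{AB}

\begin{lem}\label{ell}
Let $\max_jq_j$ be small enough. Let $\ve$ be even, with $\ve/\rho$ bounded. Suppose that $\ve$ satisfies \eqref{orth} and $\ve_{xx}-f'(\cQ)\ve=S_0+\pa_xS_1$. Then $\|\ve/\rho\|\lesssim\|S_0/\rho\|+\|S_1/\rho\|$.
\end{lem}

\begin{proof}
If not, there is a sequence with $\max_jq_j\to0$ and $\|\ve/\rho\|=1$, along which $\|S_0/\rho\|+\|S_1/\rho\|\to0$. Choose $y_n\leqslant0$ with $|\ve(y_n)|\geqslant\frac12\rho(y_n)$, and let $v_n(x)=\ve(y_n+x)/\rho(y_n)$. Then $|v_n|\leqslant e^{|x|}$. By the equation, the $v_n$ are locally Lipschitz uniformly in $n$. A subsequence converges locally uniformly to a function $v$ with $|v(0)|\geqslant\frac12$ and $|v|\leqslant e^{|x|}$.

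If $y_n$ recedes from all kinks, then $v''=k^2v$. As $k>1$, this forces $v=0$. Otherwise $x_j-y_n\to y_0$ for some $j\leqslant N$, and $v''=f'(Q(x-y_0))v$. Solutions independent of $J(x-y_0)$ grow like $e^{k|x|}$, so $v=cJ(x-y_0)$. Then \eqref{orth} gives $c=0$. In both cases we have a contradiction.
\end{proof}

\end{document}
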